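# Random Cayley graphs of finite simple groups: expansion independent of the rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** There are absolute constants $k$ and $\varepsilon>0$ such that $k$ random elements of a finite simple group of Lie type, of any rank, have spectral gap at least $\varepsilon$ with probability tending to 1 as the field grows. With no condition on the field, $O(\log r)$ random elements suffice in rank $r$, and $O(\log n)$ suffice in $A_n$. In any finite group, $O(\log\log d)$ random elements suffice for a given irreducible representation of dimension $d$. This last bound is optimal and answers a question of Lovett, Moore and Russell.

## 1. Introduction

For a tuple $g=(g_1,\dots,g_k)$ in a finite group $G$, put
$$\lambda_\pi(g)=\Big\|\frac1k\sum_i\pi(g_i)\Big\|,\qquad \lambda(g)=\max_\pi\lambda_\pi(g),$$
where $\pi$ runs over the nontrivial irreducible unitary representations. All nontrivial normalized eigenvalues of the undirected Cayley graph have modulus at most $\lambda(g)$. Random elements are independent and uniform. The letters $c,C$ denote positive absolute constants, and $\mathrm{cl}(G)$ is the number of conjugacy classes.

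### Previous results

Alon and Roichman [AR] showed that $O(\log|G|)$ random elements give an expander in any finite group. Random pairs expand in $\mathrm{SL}_2(p)$ (Bourgain–Gamburd [BG]), in Suzuki groups (Breuillard–Green–Tao [BGT]), and in all simple groups of Lie type of bounded rank (Breuillard–Green–Guralnick–Tao [BGGT]). Becker and Breuillard [BB] recently treated all generating sets in bounded rank, over most prime fields.

The gaps in [BGGT] and [BB] depend on the rank. Bounds uniform in the rank are known for specially constructed generators (Kassabov–Lubotzky–Nikolov [KLN]). For random generators the problem is long-standing; see [BGGT, §1] and [vH, §6.2]. Cassidy [Ca] handles the action of random permutations on tuples of length $n^c$. For the Cayley graphs themselves, the best bound I know that gives an absolute gap is still $O(\log|G|)$. This means $O(r^2\log q)$ elements in Lie type and $O(n\log n)$ in $A_n$.

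Wigderson conjectured that boundedly many random elements suffice for a single irreducible representation of any finite group. Lovett, Moore and Russell [LMR] showed that $\Omega(\log\log|G|)$ can be necessary. They asked to close the gap between this and $O(\log|G|)$.

### New results

**Theorem 1.** There are absolute constants $k$ and $\varepsilon>0$ with the following property. Fix any $r$, and let $G$ be a finite simple group of Lie type of rank $r$ over $\mathbb F_q$. A random $k$-tuple in $G$ satisfies $\lambda\le1-\varepsilon$ with probability tending to 1 as $q\to\infty$.

**Theorem 2.** There are absolute constants $C,\varepsilon>0$ with the following property. Let $G$ be simple of Lie type of rank $r$, or $G=A_r$. A random tuple of length $\lceil C\log 2r\rceil$ satisfies $\lambda\le1-\varepsilon$ with probability tending to 1 as $|G|\to\infty$.

**Theorem 3.** Let $\pi$ be a nontrivial irreducible representation of dimension $d$ of any finite group, and let $0<\varepsilon<1$. If $k\ge C\varepsilon^{-2}(\log\log 16d+\log(1/\varepsilon))$, then a random $k$-tuple satisfies
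$$\mathbb P(\lambda_\pi>\varepsilon)\le e^{-c\varepsilon^2k}.$$

Thus the lower bound of [LMR] is sharp. That paper notes that Wigderson's conjecture would have implied the following strengthening of the Alon–Roichman theorem. It holds even though the conjecture is false.

**Corollary 4.** In every nontrivial finite group, $O_\varepsilon(\log \mathrm{cl}(G))$ random elements satisfy $\lambda\le\varepsilon$ with probability at least $1-1/\mathrm{cl}(G)$.

*Proof.* Pyber's bound $\mathrm{cl}(G)\ge c\log|G|/(\log\log|G|)^8$ for large $|G|$ [Py] gives $\log\log16|G|\le C\log\mathrm{cl}(G)$. Apply Theorem 3 and a union bound. ∎

The constant $k$ in Theorem 1 is large, and the required size of $q$ depends on $r$. I do not prove that two elements suffice, or that boundedly many suffice for $A_n$ or over a fixed field.

### Method

The key idea of [BGT] is to treat random generators as polynomial variables. Concentration of short words is then a polynomial condition of low degree. One specialization shows that the condition is nontrivial, and the Schwartz–Zippel lemma shows that it is rare.

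Used directly, this saves only a bounded power of $q$, whereas $|G|=q^{\Theta(r^2)}$. We apply it instead to interpolation determinants. This shows that words of length $O(\log q)$ behave like a grid with respect to subvarieties. The saving can then be multiplied over about $r^2$ blocks of a longer word. This step replaces the product theorem, whose constants depend on the rank.

### Quoted results

Write $\tau$ for the normalized trace. For a matrix $g$, let $\operatorname{supp}g=\min_\zeta\operatorname{rank}(g-\zeta)$, with $\zeta$ in the algebraic closure.

* **(F1)** [BGGT, Theorem 1.2] In simple groups of Lie type of bounded rank, the Cayley graph of a random pair has spectral gap bounded below, with probability tending to 1.
* **(F2)** (Larsen–Tiep [LT]) Let $G$ be quasisimple of Lie type and $\pi$ irreducible of dimension $d$. Then $|\tau\pi(g)|\le d^{-c\log|g^G|/\log|G|}$. For classical groups of large dimension $n$, also $|\tau\pi(g)|\le d^{-c\operatorname{supp}(g)/n}$.
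* **(F3)** For simple classical groups, nontrivial irreducibles have $d_\pi\ge q^{cr}$ [LaS]. Also $\mathrm{cl}(G)\le 27.2q^r$ [FG], and $\sum_{\pi\ne1}d_\pi^{-2}\to0$ as $|G|\to\infty$ [LiS].
* **(F4)** (Roichman [Ro]) Define the *level* of a partition $\rho$ of $n$ to be $j=n-\max(\rho_1,\rho_1')$. For large $n$, its normalized character has modulus at most $e^{-cj}$ on permutations moving at least $n/2$ points.
* **(F5)** (Golden–Thompson, as used by Ahlswede–Winter [AW]) If $X_i$ are independent Hermitian matrices with $\mathbb Ee^{X_i}\le a_iI$, then $\mathbb E\,\tau e^{\sum X_i}\le\prod a_i$.

## 2. Proof of Theorem 3

Let $N(A,u)$ be the proportion of eigenvalues of a Hermitian matrix $A$ that exceed $u$. The next lemma is a matrix version of the layered induction for balanced allocations [ABKU].

**Lemma 5.** Let $U_1,\dots,U_k$ be independent random $d\times d$ unitaries with $\mathbb E\,U_i^*XU_i=\tau(X)I$ for all $X$. Put $A_i=\sum_{l\le i}\operatorname{Re}U_l$. Let $0<\eta\le1$, $\Lambda\ge0$ and $0<\beta\le(\eta^2/2k)^4$. Let $h\ge0$ be an integer with $\beta^{(5/4)^h}<1/d$. Then the probability that
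$$N(A_i,\Lambda+2\eta i)\le\beta\quad\text{for all }i\le k \tag{1}$$
holds and $A_k$ has an eigenvalue above $\Lambda+2\eta k+2h/\eta$ is at most $Ck\sqrt\beta$.

*Proof.* Put $T=2/\eta$. Let $A$ be Hermitian, $U$ unitary, and $P$ the spectral projection of $A$ onto $(u-T,\infty)$. We claim that
$$N(A+\operatorname{Re}U,\,u+2\eta)\le N(A,u)+\eta^{-2}\tau(PU^*PU). \tag{2}$$
Consider unit vectors $v$ orthogonal to the eigenvectors of $A$ above $u$, and to the right singular vectors of $PUP$ with singular value above $\eta$. These conditions have relative codimension at most the right side of (2). With $y=\|(1-P)v\|$,
$$\langle Av,v\rangle\le u-Ty^2,\qquad \operatorname{Re}\langle Uv,v\rangle\le\eta+2y+y^2\le2\eta+Ty^2 .$$
The min–max principle gives (2).

Put $N_{i,j}=N(A_i,\Lambda+2\eta i+jT)$ and $\beta_j=\beta^{(5/4)^j}$. Then $N_{0,j}=0$, and for $j\ge1$,
$$N_{i,j}\le N_{i-1,j}+\eta^{-2}Z_{i,j},$$
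where $Z_{i,j}\ge0$ has expectation $N_{i-1,j-1}^2$ given $U_1,\dots,U_{i-1}$.

By Markov's inequality, the event that $N_{i-1,j-1}\le\beta_{j-1}$ but $Z_{i,j}>\beta_{j-1}^{3/2}$ has probability at most $\beta_{j-1}^{1/2}$. The union of these events has probability at most $Ck\sqrt\beta$. Suppose none occurs and (1) holds. Induction on $j$ gives
$$N_{i,j}\le k\eta^{-2}\beta_{j-1}^{3/2}\le\beta_j\quad\text{for all }i\le k.$$
Hence $N_{k,h}<1/d$, so $N_{k,h}=0$. ∎

*Proof of Theorem 3.* Take $U_i=\zeta\pi(g_i)$ with $\zeta^4=1$. Schur's lemma gives the hypothesis of Lemma 5 and $\mathbb EU_i=0$. By convexity, $\mathbb Ee^{s\operatorname{Re}U_i}\le\cosh s\le e^{s^2/2}$. So (F5) gives $\mathbb EN(A_i,\Lambda)\le e^{-\Lambda^2/2k}$.

Choose $\Lambda=\varepsilon k/6$, $\eta=\varepsilon/12$ and $\beta=e^{-\varepsilon^2k/144}$. Then (1) fails with probability at most $k\beta$. For large $C$, the assumption on $k$ makes $\log k$ an arbitrarily small multiple of $\varepsilon^2k$. Thus Lemma 5 applies with $h=O(\log\log16d)$, and $2h/\eta\le\varepsilon k/6$.

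Outside probability $Ck\sqrt\beta\le e^{-c\varepsilon^2k}$, we therefore have $A_k\le\varepsilon k/2$ for all four values of $\zeta$. This implies $\lambda_\pi\le\varepsilon$. ∎

## 3. Counting almost invariant vectors

For a tuple $a$, put $L_a=\sum_i(1-a_i)^*(1-a_i)$. Inequalities in a group algebra are understood in every unitary representation. Let $\operatorname{tail}_\pi(a,\varepsilon)$ be the proportion of eigenvalues of $\pi(L_a)$ that are at most $\varepsilon$.

Given a random $2k$-tuple $g$, the elements $a_i=g_{2i}^{-1}g_{2i-1}$ form a random $k$-tuple. The parallelogram law and convexity give
$$\lambda_\pi(g)^2\le1-\frac{\min\operatorname{spec}\pi(L_a)}{4k}.$$
One leftover element changes the gap by at most a constant factor. **So for Theorems 1 and 2 it suffices to prove $\pi(L_a)\ge ck$ for all nontrivial irreducible $\pi$.**

**Lemma 6.** Let $\pi$ be irreducible, $0<\varepsilon,\beta\le1$, and $\operatorname{tail}_\pi(a,\varepsilon)\le\beta$. For a random $m$-tuple $y$,
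$$\mathbb E\operatorname{tail}_\pi((a,y),\varepsilon/100)\le(4\beta)^{m/2}.$$

*Proof.* Let $P$ be the spectral projection of $\pi(L_a)$ onto $[0,\varepsilon]$, and put $P_j=\pi(y_j)P\pi(y_j)^*$. By Schur's lemma, $\mathbb E\beta^{-P_j}\le2$. So (F5) gives $\mathbb EN(\sum P_j,m/2)\le2^m\beta^{m/2}$.

Let $v$ be a unit vector with $\langle \pi(L_{(a,y)})v,v\rangle\le\varepsilon/100$. Then $\|v-Pv\|\le0.1$ and $\|\pi(y_j)^*v-v\|\le0.1$. Hence $\|P_jv\|^2\ge0.64$ for all $j$. Apply min–max. ∎

**Lemma 7.** For each $\kappa>0$ there is $\alpha>0$ such that, for every integer $t\ge1$, some polynomial $f_t(z)=\sum_{t/2\le\ell\le t}c_\ell z^\ell$ satisfies $\sum|c_\ell|\le e^{\kappa t}$ and
$$0\le f_t(z)\le1,\qquad 1-f_t(z)\le(1-z)/\alpha\qquad(0\le z\le1).$$

*Proof.* Take $f_t(z)=\sum_{j\le\alpha t}\binom tj(1-z)^jz^{t-j}$ with $\alpha<1/2$ small. Its coefficients have total modulus at most $\sum_{j\le\alpha t}\binom tj2^j\le e^{\kappa t}$. The last claim is Markov's inequality for a binomial variable. ∎

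For $b\in G^{2K}$, write
$$w_b(x)=b_1xb_2x^{-1}\cdots b_{2K-1}xb_{2K}x^{-1}.$$

**Lemma 8.** Let $\gamma t\ge12$, $1\le K\le e^{\gamma t/10}$ and $M\ge1$. Let $\nu$ be a nonnegative measure on $G$ of mass at most 1, and let $\pi$ be any unitary representation. Suppose that $a$, $x\in G$, $\Omega\subset G$ and $R\in\mathbb C[G]$ satisfy:

1. $0\le R\le1$ and $\|\pi(R)v-v\|^2\le M\langle\pi(L_a)v,v\rangle$ for all $v$.
2. $R=R'+R''$, where $|R'(g)|\le e^{\gamma t/10}\nu(g)$ and $\|R''\|_1\le e^{-9\gamma t/10}$.
3. $\nu^{\otimes2K}\{b:w_b(x)\in\Omega\}\le e^{-\gamma Kt}$.
4. $|\tau\pi(g)|\le e^{-\gamma Kt}$ for $g\notin\Omega$.

Then $\operatorname{tail}_\pi((a,x),1/(100M))\le e^{-\gamma Kt/2}$.

*Proof.* We suppress $\pi$. Put $Y=R^{1/2}xR^{1/2}$, and define $y\in[0,1]$ by
$$y^{2K}=\tau((YY^*)^K)=\tau((RxRx^{-1})^K).$$
On the spectral subspace being counted, both $R^{1/2}$ and $x$ move unit vectors by at most $0.1$. So $\|Yv\|\ge\|v\|/2$ there, and the tail is at most $4^Ky^{2K}$.

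Put $\delta=e^{-9\gamma t/10}$ and $S=\tau((R'xR'x^{-1})^K)$. Conditions 2–4 give $|S|\le2e^{-4\gamma Kt/5}$.

Now expand $S$ using $R'=R-R''$. Consider a term with $j$ factors $R''$. At least $2K-2j$ of its letters $x^{\pm1}$ lie, cyclically, between two factors $R$. Splitting each $R$ as $R^{1/2}R^{1/2}$ turns these letters into copies of $Y$ or $Y^*$. By Hölder's inequality, the term has modulus at most $\delta^jy^{2K-2j}$. If $y^2\ge8K\delta$, then
$$|S-y^{2K}|\le y^{2K}\big((1+\delta/y^2)^{2K}-1\big)\le y^{2K}/2 .$$
In all cases, therefore, $y^{2K}\le\max(2|S|,(8K\delta)^K)$. The tail is at most $32^Ke^{-4\gamma Kt/5}\le e^{-\gamma Kt/2}$. ∎

We also need a standard ping-pong construction for the free group $F_2$.

**Lemma 9.** If a field $F$ has at least five elements, there is a homomorphism $\phi:F_2\to\mathrm{SL}_2(F[z^{\pm1}])$ such that, for $w\ne1$, both entries of the first column of $\phi(w)$ have top degree $|w|$.

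*Proof.* Assign to the four letters $s$ distinct lines $\ell_s\subset F^2$, none a coordinate axis. Let $P_s$ be the projection onto $\ell_s$ along $\ell_{s^{-1}}$, and put $\phi(s)=zP_s+z^{-1}P_{s^{-1}}$. For a reduced word $s_1\cdots s_L$, the vector $P_{s_1}\cdots P_{s_L}e_1$ is nonzero and lies in $\ell_{s_1}$. ∎

## 4. Proof of Theorem 1

By (F1), we may assume that $r$ exceeds a large absolute constant, so the type is classical. We sample from the cover $G=\mathbf G(\mathbb F_q)$, where $\mathbf G$ is simply connected. We need only consider representations of the simple quotient.

Embed $\mathbf G$ over $\mathbb F_q$ as a closed subgroup of a special linear group, with complexity $O_r(1)$. Put $D=\dim\mathbf G$ and $\mathfrak g=\operatorname{Lie}\mathbf G$. Throughout, $q$ is large in terms of $r$.

We use two standard consequences of Bézout's theorem and quantifier elimination.

* A constructible set of dimension $j$ and complexity $O_r(1)$ has $O_r(q^j)$ rational points. The polynomials of degree at most $\Delta$ span a space of functions on it of dimension $O_r(\Delta^j)$.
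* (Schwartz–Zippel) For bounded $k$, a polynomial of degree $\Delta$ that is not identically zero on $\mathbf G^k$ vanishes on a proportion $O_r(\Delta/q)$ of $G^k$.

Put $s=\lfloor r/4\rfloor$, so $D\le40s^2$. Over $\overline{\mathbb F}_q$, a Levi subgroup of type $A_{r-1}$ provides a subgroup $\mathrm{SL}_{4s}\le\mathbf G$.

Let $Z$ be the closed set of elements whose conjugacy class has dimension at most $D/500$. The adjoint quotient has dimension $r$, and each fibre is a finite union of classes. Hence $\dim Z\le D/500+r\le D/400$. For $g\in G\setminus Z$, counting points of the centralizer gives $|g^G|\ge|G|^{1/600}$. By (F2), there is an absolute $c_0>0$ with
$$|\tau\pi(g)|\le d_\pi^{-c_0}\qquad(g\notin Z). \tag{3}$$

### 4.1 Degenerate words have large codimension

In this subsection we work over $\overline{\mathbb F}_q$. View $\mathfrak{sl}_{4s}$ as $4\times4$ block matrices, and let $\mathfrak x\subset\mathfrak g$ be the $(2,3)$ block.

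**Lemma 10.** Let $T\subset\mathfrak g$ be a subspace with $\dim T+m\le s^2/4$. For any fixed signs, every fibre of
$$\mathbf G^m\to\operatorname{Hom}(\mathfrak x,\mathfrak g/T),\qquad(g_i)\mapsto\sum_i\pm\operatorname{Ad}(g_i),$$
has codimension at least $ms^2/2$.

*Proof.* We count points over a large field $\mathbb F_Q$ over which all the data are defined. Write a uniform element as $g_i=h_i(1+Y_i)(1+Y_i')$. Here $h_i$, $Y_i$ and $Y_i'$ are independent and uniform in $\mathbf G(\mathbb F_Q)$, the $(1,2)$ block and the $(3,4)$ block respectively. For $X\in\mathfrak x$,
$$\operatorname{Ad}(g_i)X=\operatorname{Ad}(h_i)\big[(1+Y_i)X(1-Y_i')\big].$$
This is affine in $Y_i'$. Let $V_i(Y_i)\subset\operatorname{Hom}(\mathfrak x,\mathfrak g)$ be the image of its linear part.

Let $A$ range over the span of $1$ and the $(1,2)$ block. The linear map $A\otimes Y'\mapsto(X\mapsto AXY')$ is injective, because left and right multiplication identify $M_s\otimes M_s$ with $\operatorname{End}(M_s)$. Thus $\dim V_i(Y)=s^2$, and linearly independent matrices $1+Y$ give subspaces $V_i(Y)$ in direct sum.

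Put $S_i=\operatorname{Hom}(\mathfrak x,T)+\sum_{j<i}V_j(Y_j)$, so $\dim S_i\le s^4/4$. The matrices $1+Y$ with $\dim(V_i(Y)\cap S_i)>s^2/2$ therefore span a space of dimension less than $s^2/2$. Given $h_i$ and the earlier choices, $1+Y_i$ is such a matrix with probability at most $Q^{-s^2/2}$. So the conditional expectation of $Q^{\dim S_i-\dim S_{i+1}}$ is at most $2Q^{-s^2/2}$.

Given all $h_i$ and $Y_i$, our map is affine in $(Y_i')$, of rank $\dim S_{m+1}-\dim S_1$. Hence it takes any given value with overall probability at most $2^mQ^{-ms^2/2}$. Let $Q\to\infty$ and apply the Lang–Weil estimate. ∎

**Proposition 11.** For $1000\le K\le D/800$, the set
$$\mathcal B_K=\{b\in\mathbf G^{2K}:\dim w_b^{-1}(Z)\ge D-K/1000\}$$
has complexity $O_r(1)$ and codimension at least $KD/100$.

*Proof.* The complexity bound holds because fibre dimension is constructible, uniformly in bounded complexity.

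Partition $Z$ into finitely many smooth locally closed subvarieties. For $z\in Z$, let $T_z\subset\mathfrak g$ be the right translate of the tangent space of its part. The right-translated differential of $w_b$ at $x$ is $\sum_{i=1}^{2K}(-1)^{i-1}\operatorname{Ad}(g_i)$, where
$$g_0=1,\qquad g_{2j-1}=g_{2j-2}b_{2j-1},\qquad g_{2j}=g_{2j-1}xb_{2j}x^{-1}.$$
For fixed $x$, the map $b\mapsto(g_i)$ is an isomorphism of varieties, and $g_{2K}=w_b(x)$.

Let $b\in\mathcal B_K$. A dense open subset of a largest component of $w_b^{-1}(Z)$ maps into one part of $Z$. At a point $x$ of this subset, the differential modulo $T_{g_{2K}}$ has rank at most $K/1000$. So does its restriction to $\mathfrak x$.

Maps of that rank form a subvariety of $\operatorname{Hom}(\mathfrak x,\mathfrak g/T_{g_{2K}})$ of dimension at most $KD/500$. Fix $x$ and $g_{2K}$, and apply Lemma 10 with $m=2K-1$. Letting $x$ and $g_{2K}$ vary then gives
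$$\dim\mathcal B_K\le2D+(2K-1)\Big(D-\frac D{80}\Big)+\frac{KD}{500}\le2KD-\frac{KD}{100}.\qquad∎$$

### 4.2 Short random words interpolate

Call a family of matrices *$\Delta$-independent* if arbitrary values on it can be interpolated by a polynomial of degree at most $\Delta$. Invertible affine changes of coordinates preserve this property.

Take a free group on 100 *skeleton* letters, one *lamp* letter $u$, and letters $y_1,\dots,y_m$. Let $\mu$ be the law of
$$u^{-\omega'}\sigma^{-1}\sigma'u^{\omega},$$
where $\sigma,\sigma'$ are uniform skeleton letters and $\omega,\omega'$ are uniform bits, all independent. Then $\mu=\theta^*\theta$ for a probability measure $\theta$, so $0\le\mu\le1$.

Put $t=\lfloor\log q\rfloor$, $J=\lfloor t/(32D)\rfloor$ and $\Delta=2^J$. A *cube* is a family of between $\Delta^{399D/400}$ and $\Delta^D$ words that becomes $D\Delta$-independent under some assignment of the letters in $\mathbf G$, over some extension field.

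**Proposition 12.** There is an absolute $m$ with the following property. Let $v_j\sim\mu^{\ell_j}$ be independent, with $t/2\le\ell_j\le t$. Apart from mass $O_r(e^{-ct})$, the law of $y_1v_1\cdots y_mv_m$ is a mixture of uniform measures on cubes.

*Proof.* **Step 1: records.** By Bertrand's postulate, choose a prime $p'$ such that $H=\mathrm{SL}_2(p')$ satisfies $r/40\le|H|\le s$. Let $\Sigma\subset H$ consist of the identity, the two standard elementary matrices and their inverses. By Selberg's theorem, the walk generated by $\Sigma$ has an absolute two-sided spectral gap.

Map the skeleton letters to the $4\cdot5\cdot5$ elements of $F_2\times H\times H$ whose first coordinate is a letter and whose other coordinates lie in $\Sigma$. For a walk of length $\ell\in[t/2,t]$, let $(w_l,h_l,h_l')$ be the image of its skeleton after $l$ steps. Call $(h_l,h_l')$ the *site* at time $l$. Call $l\ge1$ a *record* if $|w_l|$ exceeds all earlier lengths.

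Outside probability $O_r(e^{-ct})$, both of the following hold.

* There are at least $\ell/4$ records. Indeed, $w_\ell$ is a $2\ell$-step simple random walk on $F_2$, so $|w_\ell|\ge\ell/2$ outside probability $e^{-c\ell}$.
* Every set of at most $|H|^2/20$ sites is visited at most $\ell/8$ times. This follows from the expander Chernoff bound [Gi] and a union bound over $O_r(1)$ sets.

Call a site *heavy* if at least $\ell/(16|H|^2)\ge J$ records occur there. The other sites account for at most $\ell/16$ records, so heavy sites are visited more than $\ell/8$ times. There are therefore more than $|H|^2/20\ge cD$ heavy sites.

**Step 2: a specialization.** Let $z,\xi$ be indeterminates over $\overline{\mathbb F}_q$. Let $\phi_\xi$ be the homomorphism of Lemma 9 conjugated by $\operatorname{diag}(1,\xi)$, so that its $(2,1)$ entry is multiplied by $\xi$. Represent $(w,h,h')$ in $\mathrm{SL}_{4|H|}\le\mathbf G$ by
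$$(\phi_\xi(w)\otimes\operatorname{reg}h)\oplus\operatorname{reg}h'\oplus\operatorname{reg}h',$$
where $\operatorname{reg}$ is the regular representation.

Let $E_{h,h'}$ be the matrix unit sending $\delta_{h'}$ in the second summand to $e_1\otimes\delta_h$. Distinct sites give root vectors for distinct roots. Assign $u=1+\xi E_{1,1}$. The conjugates of $u$ by skeleton elements commute with each other, and the conjugate at time $l$ is
$$1+\xi\,\phi(w_l)_{11}E_{h_l,h_l'}+O(\xi^2). \tag{4}$$

**Step 3: covering the roots.** The roots attached to sites lie in one Weyl orbit $\Phi_0$, and $|\Phi_0|\ge D-3r$. Fix $m$ skeletons satisfying Step 1. Translating their sets of heavy roots by independent random Weyl elements leaves an expected proportion at most $(1-c)^m$ of $\Phi_0$ uncovered. So, for a large absolute $m$, there are Weyl representatives $n_1,\dots,n_m$ whose translates cover a set $\Psi$ of at least $399D/400$ roots.

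For each $\alpha\in\Psi$, select one walk and heavy site that cover it, and $J$ records at that site. Condition on all the bits except the bits $\omega_l$ at the selected records. What remains is the uniform measure on a family of $\Delta^{|\Psi|}$ words. We show that this family is a cube.

In the specialization, $v_j(\omega)=u_j(\omega)v_j(0)$, where $u_j(\omega)$ is the product of the selected conjugates (4) with $\omega_l=1$. Assign $y_1=n_1$ and $y_{j+1}=v_j(0)^{-1}n_j^{-1}n_{j+1}$. Up to a fixed right factor, our words become
$$g_\omega=\prod_jn_ju_j(\omega)n_j^{-1}=1+\xi\sum_{\alpha\in\Psi}\zeta_\alpha(\omega)X_\alpha+O(\xi^2).$$
The $X_\alpha$ are linearly independent root vectors, and $\zeta_\alpha=\sum_l\omega_l\phi(w_l)_{11}$, summed over the records selected for $\alpha$. By Lemma 9, these $J$ Laurent polynomials have distinct degrees. So $\zeta_\alpha$ takes $\Delta$ distinct values. Different roots use disjoint sets of bits.

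The matrices $(g_\omega-1)/\xi$ are polynomial in $\xi$. At $\xi=0$ they form a grid of side $\Delta$ in dimension $|\Psi|$, which is $D\Delta$-independent. Independence is the nonvanishing of a minor of an evaluation matrix, so it also holds for indeterminate $\xi$. ∎

### 4.3 Conclusion

Assign the letters a random tuple $a$ in $G$. Let $\gamma\le1$ be a small absolute constant, and take $f_t$ from Lemma 7 with $\kappa=\gamma/(20m)$. The constants $c$ below do not depend on $\gamma$. Put
$$T=y_1f_t(\mu)\cdots y_mf_t(\mu),\qquad R=TT^*.$$
Since $\mu$ is supported on words of length at most 4, we have $(1-f_t(\mu))^2\le(1-\mu)/\alpha\le CL_a/\alpha$. The element $R$ is a product of boundedly many contractions of this kind and letters $y_j^{\pm1}$. So condition 1 of Lemma 8 holds, with $M$ depending only on $\gamma$.

Expanding the polynomials writes $R$ as a linear combination of laws of random words, with coefficients of total modulus at most $e^{\gamma t/10}$. Each random word is one from Proposition 12, multiplied on the right by an independent word. Right translates of cubes are cubes. Form a probability mixture of these laws, with weights proportional to the moduli of the coefficients. Apart from mass $O_r(e^{-ct})$, it is a mixture of uniform measures on cubes.

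For each cube, some interpolation minor is a nonzero polynomial in $a$, of degree $O_r(\Delta^{D+1}t)=O_r(q^{1/10})$. By Schwartz–Zippel, the cube fails to be $D\Delta$-independent at $a$ with probability $O_r(q^{-9/10})$. By Markov's inequality, with probability $1-o(1)$ the failing cubes have total weight at most $q^{-1/2}$.

Discard these cubes and the exceptional mass, a total of at most $e^{-\gamma t}$. Let $\nu$ be the image in $G$ of what remains. Condition 2 holds.

Let $B_1,\dots,B_{2K}\subset G$ be retained cubes, with $1000\le K\le D/800$. Their Cartesian product is $2KD\Delta$-independent, as is every subset of it. Proposition 11 therefore gives
$$\frac{|\mathcal B_K\cap\prod B_i|}{\prod|B_i|}\ll_r\frac{\Delta^{2KD-KD/100}}{\Delta^{2KD-KD/200}}\ll_r2^{-Kt/6400}.$$
For $b\notin\mathcal B_K$ and random $x\in G$, we have $\mathbb P(w_b(x)\in Z)\ll_rq^{-K/1000}$. Thus
$$\mathbb E_x\,\nu^{\otimes2K}\{b:w_b(x)\in Z\}\le e^{-2\gamma Kt}.$$
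With probability $1-o(1)$, condition 3 holds with $\Omega=Z\cap G$ for all these $K$ at once.

Given $\pi\ne1$, take $K=\lfloor\min(c_0,1/800)\log_qd_\pi\rfloor$. This is in the permitted range, because $q^{cr}\le d_\pi\le q^D$ and $r$ is large. Condition 4 follows from (3). Lemma 8 gives absolute $\varepsilon_0,c_1>0$ with
$$\operatorname{tail}_\pi((a,x),\varepsilon_0)\le d_\pi^{-c_1}\quad\text{for all }\pi\ne1.$$

Add a sufficiently large absolute number of random elements. By Lemma 6, the expected tail at $\varepsilon_0/100$ becomes at most $d_\pi^{-3}$. A nonzero tail is at least $1/d_\pi$. So all the tails vanish outside probability $\sum_{\pi\ne1}d_\pi^{-2}=o(1)$. This proves Theorem 1. ∎

## 5. Proof of Theorem 2

By (F1), we may again assume that the rank is large. Let $G$ be $A_n$, or one of $\mathrm{SL}_n(q)$, $\mathrm{SU}_n(q)$, $\mathrm{Sp}_n(q)$, $\Omega_n^{(\pm)}(q)$. In the classical case let $F^n$ be the natural module, and put $Q=|F|$.

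To use Lemma 5 for all representations at once, we need an initial tail bound that survives a union bound. Define the following parameters.

| | $A_n$ | classical |
|---|---|---|
| $t_0$ | $\lfloor n^{1/4}/10\rfloor$ | $\lceil\log q+\log^2n\rceil$ |
| $K_0$ | $t_0$ | $\lfloor n\log q/(200t_0)\rfloor$ |
| $\Omega_1$ | at least $12t_0^3$ fixed points | $\operatorname{supp}<n/4$ |
| $\Omega$ | at least $n/2$ fixed points | $\operatorname{supp}<n/8$ |

**Lemma 13.**

(a) If $1\ne w\in F_2$ and $|w|\le t_0$, then $\mathbb P(w(a_1,a_2)\in\Omega_1)\le e^{-t_0/4}$ for a random pair $(a_1,a_2)$.

(b) If $1\le K\le K_0$ and all $b_i\notin\Omega_1$, then $\mathbb P_x(w_b(x)\in\Omega)\le e^{-K_0t_0}$.

*Proof.* We use the trajectory method of Broder and Shamir [BS]; see [EJ] for classical groups. Let $W=b_1x_1\cdots b_Lx_L$, where the $b_j$ are constants and each $x_j$ is a random generator or its inverse. Call $b_j$ *critical* if $j\ge2$ and $x_{j-1}=x_j^{-1}$ as letters. A reduced word without constants has no critical ones. We evaluate $W$ on a point from right to left, revealing values of the generators when they are queried.

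*Alternating groups.* Suppose critical constants have at most $f$ fixed points. Follow $s$ independent uniform points, where $sL\le n/4$. A new query has an answer uniform on at least $n/2$ points. At most $sL+f$ answers cause the next query to be already known, and one answer to the last query closes the trajectory. The first query is known with probability at most $sL/n$.

So each point is fixed with conditional probability at most $4L(sL+f)/n$. Markov's inequality for the $s$-th moment gives
$$\mathbb P(\operatorname{fix}W\ge B)\le\big(4L(sL+f)/B\big)^s.$$
For (a) take $s=t_0$ and $f=0$. For (b) take $s=t_0^2$ and $f=12t_0^3$.

*Classical groups, short words.* Suppose $L\le n/100$ and critical constants have support at least $s$, where $n/4\le s\le n$. Follow one uniform vector $v$. By the orbit estimates in [LT, §2], a query outside the subspace where its letter is known has an answer $z$ uniform on at least $Q^{n-L-3}$ vectors.

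Let $S$ be the span of all vectors seen before $z$, so $\dim S\le2L$. Let $b$ be the next constant. The next query is new unless $bz\in S$, or $b$ is critical and $bz\in S+Fz$. At most $Q^{2L+1+n-s}$ vectors $z$ satisfy this. At the last step, $Wv\in Fv$ also forces $bz\in S$. Hence $\mathbb P(Wv\in Fv)\le Q^{4L+4-s}$.

If $\operatorname{supp}W<s/2$, the eigenspace of dimension above $n/2$ is defined over $F$. It contains $v$ with probability at least $Q^{-s/2}$. Therefore
$$\mathbb P(\operatorname{supp}W<s/2)\le Q^{4L+4-s/2}\le Q^{-n/20}.$$
Taking $s=n/4$ proves (b). Taking $s=n$ proves (a) when $t_0\le n/100$.

*Classical groups, $t_0>n/100$.* Now $\log q\ge n/200$ and $t_0\le2\log q$. We need a Schwartz–Zippel bound with explicit dependence on $n$. Let $f$ be a polynomial of degree $\Delta\le q/2$ in the entries of $g^{\pm1}$, and suppose $B=\{g\in G:f(g)\ne0\}$ is nonempty.

A long root subgroup has the form $\{1+yX:y\in\mathbb F_q\}$ with $X^2=0$. On each coset meeting $B$, the function $f$ has at most $\Delta$ zeros. So $|Bu\setminus B|\le2\Delta|B|/q$ for every long root element $u$. By (F2), averaging over the class of $u$ has spectral gap at least $c/n$. Applying this to the indicator of $B$ gives $1-|B|/|G|\le Cn\Delta/q$. Applying the bound twice gives the same estimate on $G^2$.

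By Lemma 9, $w$ takes a nonscalar value on $\mathrm{SL}_2(q)$, since $q-1>2t_0$. Embed $\mathrm{SL}_2(q)$ diagonally in a Levi subgroup, with at least $m=\lceil n/4\rceil$ natural summands in $F^n$. This gives a value $g$ of $w$ and vectors $v_i$ such that $v_1,\dots,v_m,gv_1,\dots,gv_m$ are linearly independent.

A minor witnessing this has degree at most $nt_0$ in the generators and their inverses. Its nonvanishing forces support at least $m$. So the probability in (a) is at most $Cn^2t_0/q\le q^{-1/2}\le e^{-t_0/4}$. ∎

For classical groups, put $\beta_\pi=q^{-4n}$ for every nontrivial irreducible of the simple quotient, and put $t_1=t_0$. For $A_n$, put $t_1=\lceil\log^2n\rceil$, and put $\beta_\pi=e^{-8\sqrt j}$ for irreducibles of level $j\ge t_1$. Call all these representations *main*.

The standard bound for the partition function shows that $A_n$ has at most $2e^{3\sqrt j}$ irreducibles of level $j$. Together with (F3), this gives
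$$\sum_{\pi\text{ main}}\sqrt{\beta_\pi}=\begin{cases}O(n^{-1/2})&\text{for }A_n,\\ O(q^{-n})&\text{for classical groups.}\end{cases} \tag{5}$$

**Lemma 14.** There are absolute $k_1$ and $\varepsilon_1\in(0,1)$ such that a random $k_1$-tuple $a$ satisfies $\operatorname{tail}_\pi(a,\varepsilon_1)\le\beta_\pi$ for all main $\pi$, outside probability $O(e^{-ct_1}+\sum\beta_\pi)$.

*Proof.* Let $\mu$ be the lazy simple random walk on $F_2$, evaluated at a random pair. For a small absolute $\gamma$ and $t_1\le t\le t_0$, put $R=f_t(\mu)$ with $\kappa=\gamma/10$. Condition 1 of Lemma 8 holds as before.

Normalize $\sum|c_\ell|\mu^\ell$ to a probability measure. By Kesten's exponential bound on return probabilities in $F_2$ and Lemma 13(a), its expected mass on $\Omega_1$ is at most $e^{-2\gamma t}$. Let $\nu$ be its restriction to $G\setminus\Omega_1$, and let $x$ be random. Markov's inequality and Lemma 13(b) give conditions 2 and 3 for all these $t$ and all $K\le K_0$, outside probability $O(e^{-\gamma t_1})$. Also $K\le n\le e^{\gamma t/10}$.

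For classical groups, take $(t,K)=(t_0,K_0)$. Condition 4 follows from (F2) and (F3), so the tail is at most $q^{-cn}$.

For $A_n$ and level $j$, take $t=\min(j,t_0)$ and $K=\min(K_0,\lfloor j/t\rfloor)$. Then $c\sqrt j\le Kt\le j$. By (F4), Lemma 8 applies to the restriction of the corresponding representation of $S_n$. Passing to an irreducible constituent at most doubles the tail.

In both cases the tail is at most $\beta_\pi^c$. By Lemma 6, boundedly many further random elements reduce its expectation to at most $\beta_\pi^2$. Markov's inequality and a union bound finish the proof. ∎

Now take a random $k$-tuple $a$, with $k$ a large constant multiple of $\log n$. Split it into blocks of length $k_1$, and suppose that every complete block satisfies Lemma 14.

Fix a main $\pi$. Put $A_i=\sum_{l\le i}\operatorname{Re}\pi(a_l)$ and $\vartheta=\varepsilon_1/(2k_1)$. Intersect the spectral subspaces above $\varepsilon_1$ of all the blocks. The intersection has relative codimension at most $k\beta_\pi$, and its unit vectors satisfy
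$$\langle A_iv,v\rangle\le i-\frac{\varepsilon_1}2\lfloor i/k_1\rfloor\le1+(1-\vartheta)i.$$
Thus (1) holds with $\Lambda=1$, $\eta=(1-\vartheta)/2$ and $\beta=k\beta_\pi$.

Since $\beta_\pi\le n^{-8}$, Lemma 5 applies. We may take $h=O(\log n)$, because $\log d_\pi\le n^2\log(1/\beta)$. We obtain
$$A_k\le1+(1-\vartheta)k+8h\le(1-\vartheta/2)k,$$
that is, $\pi(L_a)\ge\vartheta k$. The total failure probability over all main $\pi$ is
$$O\Big(k^2\big(e^{-ct_1}+\sum\sqrt{\beta_\pi}\big)\Big),$$
which tends to 0 as $|G|\to\infty$, by (5).

There remain the $O(n^4)$ nontrivial irreducibles of $A_n$ of level below $t_1$. By Theorem 3, each has $\lambda_\pi(a)\le1/2$, and hence $\pi(L_a)\ge k$, outside probability $e^{-ck}$. A union bound completes the proof of Theorem 2. ∎
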